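\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{definition}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\ones}{\bm{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cc}{cc}

\title{Near-Optimal Lower Bounds on General Branch-and-Bound Trees\\ for Compact Integer Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
General branch-and-bound may split a node along any integer hyperplane, with no limit on its coefficients. We construct stable set and vertex cover instances, on graphs with $N$ vertices and polylogarithmic degree, that require general branch-and-bound trees of size $2^{N/\log^{O(1)}N}$. In terms of the encoding length $L$ the bound is $2^{L/\log^{O(1)}L}$, which is best possible for 0/1 programs up to the polylogarithmic factor. The exponential bounds of Dey, Dubey and Molinaro need exponentially many constraints, and the bound of Gl\"aser and Pfetsch for a compact program is $2^{\Omega(N^{1/6-\e})}$. We also prove a $2^{\Omega(N)}$ bound for polytopes with polynomially many constraints, which holds after Gaussian noise of constant variance is added to the non-zero coefficients. As a by-product, we obtain a function in NP on $N$ inputs whose monotone circuits have size $2^{N/\log^{O(1)}N}$.
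\end{abstract}

\section{Introduction}

Exact solvers for the integer program
\begin{equation}\tag{IP}
\max\{\ip{c}{z} : Az\le b,\ z\in\Z^N\}
\end{equation}
are built around the branch-and-bound (BB) method of Land and Doig~\cite{LD}. The method starts from the linear programming (LP) relaxation and repeatedly replaces a subproblem by two, adding $\ip{\pi}{z}\le\pi_0$ to one and $\ip{\pi}{z}\ge\pi_0+1$ to the other. Since $\pi$ and $\pi_0$ are integral, no integer point is lost. A subproblem is abandoned once its LP shows that it holds nothing better than a known solution. The resulting tree is called \emph{simple} if every $\pi$ is a unit vector, and \emph{general} if $\pi$ is unrestricted. In proof complexity, general trees are known as Stabbing Planes proofs~\cite{SP}.

We ask how large a general tree can be forced to be \emph{in comparison with the size of the input}. This is the relevant scale for a solver, which has to read its input before it branches.

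\subsection{Earlier bounds on the size of branch-and-bound trees}

\paragraph{Upper bounds.}
Complete enumeration solves a 0/1 program in $N$ variables with $2^{N+1}-1$ nodes. Much smaller trees exist in fixed dimension~\cite{Lenstra}, for random programs with a fixed number of constraints~\cite{DDMrandom}, and for Tseitin formulas~\cite{SP}.

\paragraph{Lower bounds and connections to monotone circuits.}
Exponential lower bounds for simple trees go back to Jeroslow~\cite{Jeroslow} and Chv\'atal~\cite{Chvatal}. For general trees, Dadush and Tiwari~\cite{DT} gave an exponential bound for the cross-polytope, which has $2^N$ facets. They asked for such a bound with polynomially many inequalities. Dey, Dubey and Molinaro~\cite{DDM} proved exponential bounds for packing, set-cover and TSP instances, and for a cross-polytope with Gaussian noise. These instances also have exponentially many constraints, and the bounds are not superpolynomial in their size.

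For compact programs, Fleming et al.~\cite{FGI} obtained lower bounds when the coefficients of the disjunctions are bounded. Gl\"aser and Pfetsch removed this restriction.

\begin{thm}[\cite{GP}]\label{thm:GP}
There are integer-infeasible 0/1 programs with $N$ variables and polynomial encoding length for which every general BB tree has size $2^{\Omega(N^{1/6-\e})}$, for each fixed $\e>0$.
\end{thm}

They also prove a bound of $2^{N^{\Omega(1)}}$ for random CNF formulas of logarithmic width. Their method converts a tree into a monotone real circuit, so its reach is set by the available circuit lower bounds. The best of these for a function in NP has the square root of the input length in the exponent~\cite{CKR}; see~\cite{CFMSY} for a recent account. To our knowledge, no bound of the form $2^{L^{1/2+\e}}$ for a pure 0/1 program of encoding length $L$ was known, even for Chv\'atal--Gomory (CG) proofs.

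\subsection{Contributions and relationship to earlier results}

\paragraph{Contributions.}
Our main result, Theorem~\ref{thm:main}, gives graphs with $N$ vertices and polylogarithmic degree on which the unweighted stable set problem requires trees of size $2^{N/\log^{O(1)}N}$. The same holds for vertex cover. Our second result, Theorem~\ref{thm:noise}, gives randomly perturbed polytopes with polynomially many constraints that require trees of size $2^{\Omega(N)}$. Neither result restricts the coefficients of the disjunctions.

\paragraph{Comparison to previous results.}
\begin{enumerate}
\item \emph{Near-optimal dependence on the input size.} The packing and set-cover instances of~\cite{DDM} have $2^{\Omega(N)}$ constraints. Ours have $N\log^{O(1)}N$ constraints with at most two non-zero coefficients each, so their sparse encoding has length $L=N\log^{O(1)}N$. The exponent $1/6-\e$ of Theorem~\ref{thm:GP} improves to $1-o(1)$.

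\item \emph{Fully exponential and smoothed bounds for compact programs.} Theorem~\ref{thm:noise} has the same $2^{\Omega(N)}$ conclusion and the same noise variance as the perturbed cross-polytope theorem~\cite[Theorem~2]{DDM}, with $N^{O(1)}$ constraints in place of $2^N$. This answers the question of~\cite{DT} with the optimal order of the exponent.

\item \emph{Passing the square-root exponent.} The proof of Theorem~\ref{thm:main} does not rely on an existing circuit lower bound. It yields a new one, with exponent $N^{1-o(1)}$ in place of $N^{1/2}$ (Corollary~\ref{cor:circuits}).
\end{enumerate}

The graphs are obtained by the probabilistic method, and we have not tried to optimize the (large) constants in the exponents. We do not settle whether a bound of $2^{\Omega(N)}$ is possible with $O(N)$ non-zero coefficients.

\subsection{Roadmap and notation}

From now on all BB trees are general. Section~\ref{sec:def} defines BB trees and triangle refutations, and Section~\ref{sec:reduction} converts the former into the latter. Section~\ref{sec:packing} treats packing and set-cover, and Section~\ref{sec:noise} treats perturbed polytopes.

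We write $[n]=\{1,\dots,n\}$, and $\log$ has base 2. The restriction of a vector $x$ to a set of coordinates $e$ is $x|_e$. The uniform probability measure on the finite set at hand is $\mu$. A \emph{rectangle} is a set of the form $X\times Y$. We use Hoeffding's inequality in the following form: a sum of $\nu$ independent variables with values in $[0,R]$ falls at least $\lambda$ below its mean with probability at most $\exp(-2\lambda^2/(\nu R^2))$. The parameter $n$ is always assumed to be sufficiently large.

\section{Branch-and-bound trees and triangle refutations}\label{sec:def}

We use the abstract trees of~\cite{DDM}.

\begin{definition}[BB tree]
A \emph{BB tree} is a rooted tree in which each internal node has two children. The edges to them carry inequalities $\ip{\pi}{z}\le\pi_0$ and $\ip{\pi}{z}\ge\pi_0+1$, with $\pi,\pi_0$ integral. Let $C_v$ be the set of inequalities on the path from the root to a node $v$. For a polytope $P$, the \emph{atom} of $v$ is the set of points of $P$ that satisfy $C_v$.
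\begin{itemize}
\item The tree \emph{proves the integer-infeasibility} of $P$ if the atoms of all leaves are empty.
\item The tree \emph{solves} $\max\{\ip{c}{z}:z\in P\cap\Z^N\}$ if the atom of each leaf is empty, or has an integral optimal solution, or has optimal value at most that of another atom with an integral optimal solution.
\end{itemize}
The \emph{size} of the tree is its number of nodes.
\end{definition}

Our lower bounds are proved in a combinatorial model from communication complexity~\cite{Sok17,HPnote,GGKS}. Let $\X$ and $\Y$ be non-empty finite sets.

\begin{definition}[Triangle refutation]
A \emph{triangle} is a set $\{(x,y)\in\X\times\Y:f(x)>g(y)\}$, where $f$ and $g$ take values in a common totally ordered set. Let $\cA$ be a non-empty family of subsets of $\X\times\Y$, called \emph{axioms}. A \emph{triangle refutation from $\cA$} of length $\ell$ is a sequence of triangles $T_1,\dots,T_\ell$ such that $T_\ell=\X\times\Y$ and each $T_i$ lies in the union of two (possibly equal) members of $\cA\cup\{T_1,\dots,T_{i-1}\}$.
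\end{definition}

Suppose that $\X\subseteq\Z^{d_1}$ and $\Y\subseteq\Z^{d_2}$. For a linear inequality $\iota$ on $\R^{d_1+d_2}$, let $V(\iota)$ be the set of pairs in $\X\times\Y$ that violate it. Moving the terms in $y$ to the right-hand side shows that $V(\iota)$ is a triangle.

\section{Framework for reducing BB trees to triangle refutations}\label{sec:reduction}

The next proposition is a sharper counterpart of the interpolation theorem of~\cite{GP}. It uses their idea of binary search, together with recursion on faces and on the smaller subtree as in~\cite{DT,FGI}. The new point is that we search over ranks inside the current block of points, so that all nested searches share one budget of $b$ bits. This avoids the loss of a logarithmic factor in the exponent, which matters in Section~\ref{sec:noise}.

\begin{proposition}[Trees to triangles]\label{prop:sim}
Let $d=d_1+d_2$, and let $\X\subseteq\Z^{d_1}$ and $\Y\subseteq\Z^{d_2}$ satisfy $|\X|+|\Y|\le2^b$ for an integer $b$. Let $P\subseteq\R^d$ be a polytope such that $V(\iota)$ lies in a member of $\cA$ for each defining inequality $\iota$ of $P$. Suppose a BB tree with $s$ leaves proves the integer-infeasibility of $P$, and put $r=\lfloor\log s\rfloor$. Then there is a triangle refutation from $\cA$ of length at most
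\[
(d+1)\,s\binom{b+r}{r}.
\]
\end{proposition}

\begin{proof}
We build the refutation by appending triangles to a list. A set is \emph{covered} if it lies in a single axiom or in a single triangle already listed.

A \emph{frame} is a map $\phi$ from the disjoint union of $\X$ and $\Y$ to a totally ordered set. Let $T^>_\phi$, $T^\ge_\phi$ and $E_\phi$ be the sets of pairs with $\phi(x)>\phi(y)$, $\phi(x)\ge\phi(y)$ and $\phi(x)=\phi(y)$, respectively. A level set of $\phi$ is \emph{mixed} if it meets both $\X$ and $\Y$. The frame has \emph{order} $a$ if each mixed level set has at most $2^a$ elements. For every triangle $T$, the set $T^>_\phi\cup(E_\phi\cap T)$ is a triangle, by lexicographic comparison.

\medskip\noindent\emph{Claim.} Let $v$ be a node whose subtree has $s_v$ leaves, let $r_v=\lfloor\log s_v\rfloor$, and let $\phi$ be a frame of order $a$. Suppose that $T^>_\phi$ is covered, and that $E_\phi\cap V(\iota)$ is covered for each $\iota\in C_v$. Then we can append at most $(d+1)s_v\binom{a+r_v}{r_v}$ triangles, the last of which is $T^\ge_\phi$.

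\medskip
The proposition is the case where $v$ is the root and $\phi$ is constant. We prove the claim by induction on $s_v$.

Let $v$ be a leaf. By Helly's theorem and Farkas' lemma, there are $t\le d+1$ inequalities $\iota_1,\dots,\iota_t$, each defining $P$ or belonging to $C_v$, with positive multiples that sum to $0\le-1$. Let $\kappa_i$ be the $i$-th partial sum, with $\kappa_0$ the inequality $0\le0$, and let $T_i=T^>_\phi\cup(E_\phi\cap V(\kappa_i))$. Then $T_0=T^>_\phi$, $T_t=T^\ge_\phi$, and
\[
T_i\subseteq T_{i-1}\cup(E_\phi\cap V(\iota_i)).
\]
So we may append $T_1,\dots,T_t$.

Now let $v$ have children $v_1,v_2$ with $s_{v_1}\le s_{v_2}$, reached through the inequalities $\iota_1,\iota_2$. Write $V(\iota_2)=\{(x,y):f(x)>g(y)\}$. Sort each mixed level set of $\phi$ by increasing value of $f$ or $g$, placing elements of $\X$ first in case of ties. Let $\rho\in\{0,\dots,2^a-1\}$ give the position of an element in its level set, and put $\rho=0$ on the other level sets. A pair in $E_\phi$ lies in $V(\iota_2)$ exactly when $\rho(x)>\rho(y)$. For $0\le l\le a$ define
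\[
S_l=T^>_\phi\cup\big\{(x,y)\in E_\phi:\lfloor\rho(x)/2^l\rfloor>\lfloor\rho(y)/2^l\rfloor\big\}.
\]
The set $S_a=T^>_\phi$ is covered. Assume that $S_{l+1}$ is covered, and consider the lexicographically ordered frame
\[
\psi(x)=\big(\phi(x),\lfloor\rho(x)/2^l\rfloor\big),\qquad
\psi(y)=\big(\phi(y),\lfloor\rho(y)/2^l\rfloor+1\big).
\]
It has order $l+1$, and
\[
T^>_\psi\subseteq S_{l+1},\qquad T^\ge_\psi=S_l,\qquad E_\psi\subseteq E_\phi\cap V(\iota_2).
\]
No integer point violates both $\iota_1$ and $\iota_2$, so $E_\psi\cap V(\iota_1)=\emptyset$. Hence the claim applies to $v_1$ and $\psi$, and it covers $S_l$.

After doing this for $l=a-1,\dots,0$, the set $E_\phi\cap V(\iota_2)\subseteq S_0$ is covered. We finish by applying the claim to $v_2$ and $\phi$. Since $r_{v_1}\le r_v-1$ and $r_{v_2}\le r_v$, the number of appended triangles is at most
\[
(d+1)\left[s_{v_1}\sum_{l=1}^{a}\binom{l+r_v-1}{r_v-1}+s_{v_2}\binom{a+r_v}{r_v}\right]
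\le(d+1)s_v\binom{a+r_v}{r_v}.\qedhere
\]
\end{proof}

\section{BB hardness for sparse packing polytopes and set-cover}\label{sec:packing}

For a graph $G$ on $N$ vertices, consider the packing polytope
\[
P_G=\{z\in[0,1]^N: z_u+z_v\le1\text{ for every edge }uv\text{ of }G\}.
\]

\begin{thm}\label{thm:main}
For infinitely many $N$ there is a graph $G$ with $N$ vertices and maximum degree $O(\log^{136}N)$ such that every BB tree solving $\max\{\ip{\ones}{z}:z\in P_G\cap\Z^N\}$ has size
\[
2^{\Omega(N/\log^{185}N)}.
\]
\end{thm}

The proof follows the outline of Razborov's approximation method~\cite{Raz85}, in the form used in~\cite{GGKS}: we go through a refutation and simplify each triangle by deleting a few rows and columns. Our approximators, however, are \emph{communication protocols} that find a violated constraint. The union of two triangles with short protocols has a protocol at most twice as long. By a rank argument, such a set contains no ``rich'' rectangle (Section~\ref{sec:rank}). The Park--Pham theorem then turns the absence of rich rectangles into a new short protocol (Section~\ref{sec:compress}).

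Related sunflower lemmas are used in~\cite{CKR,LMMPZ} with exponentially small failure probability, which costs a polynomial factor in the size of the instance. The rank argument tolerates constant failure probability. This is why an alphabet of polylogarithmic size suffices here.

\subsection{The instance}

Let $q$ be the smallest prime with $q\ge\lceil\log n\rceil^4$, so that $q=\Theta(\log^4n)$. Set
\[
M=nq^{17},\qquad W=\lfloor n/q^5\rfloor,\qquad w=\lfloor n/q^{13}\rfloor,\qquad
\Delta=\frac{W^2}{2nq^2}-2=\Theta(n/q^{12}).
\]
For each $j\in[M]$ we choose a \emph{scope} $e_j\subseteq[n]$ of size 16 and a pattern $c^j\in\F_q^{e_j}$. For $J\subseteq[M]$, let $\partial J$ be the set of coordinates that lie in $e_j$ for exactly one $j\in J$.

\begin{lemma}\label{lem:instance}
The scopes and patterns can be chosen so that:
\begin{enumerate}
\item[(i)] for every $a\in\F_q^n$ there is $j$ with $a|_{e_j}=c^j$;
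\item[(ii)] $|\partial J|\ge6|J|$ whenever $|J|\le2W$;
\item[(iii)] every coordinate lies in at least one and at most $q^{18}$ scopes.
\end{enumerate}
\end{lemma}

\begin{proof}
Make all choices independently and uniformly. Item (i) fails with probability at most $q^n(1-q^{-16})^M\le q^ne^{-nq}=o(1)$.

If $|J|=t$ and $|\partial J|<6t$, then the scopes indexed by $J$ cover at most $8t+|\partial J|/2<11t$ coordinates. For $1\le t\le2W$, the probability that such a $J$ exists is at most
\[
\binom Mt\binom n{11t}\Big(\frac{11t}{n}\Big)^{16t}
\le\Big(e^{12}\,11^5\,q^{17}(t/n)^4\Big)^t=\big(O(q^{-3})\big)^t.
\]
The sum over $t$ is $o(1)$.

The number of scopes containing a given coordinate is binomial with mean $16q^{17}$. So (iii) fails with probability at most $n\big(e^{-16q^{17}}+(16e/q)^{q^{18}}\big)=o(1)$.
\end{proof}

Fix such a choice, and let $\X=\Y=\F_q^n$. A pair $(x,y)$ \emph{violates constraint $j$} if $(x-y)|_{e_j}=c^j$. By (i), every pair violates some constraint. Our axioms are the rectangles
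\[
R_{j,a}=\{x:x|_{e_j}=a\}\times\{y:y|_{e_j}=a-c^j\},\qquad j\in[M],\ a\in\F_q^{e_j}.
\]
Theorem~\ref{thm:main} will follow from Proposition~\ref{prop:sim} and the next statement.

\begin{proposition}\label{prop:triangles}
Every triangle refutation from the axioms $R_{j,a}$ has length greater than $2^{w-3}$.
\end{proposition}

We need three definitions for its proof. In a deterministic communication protocol, Alice holds $x$, Bob holds $y$, and they exchange bits until the transcript determines an output. If at most $t$ bits are ever exchanged, the transcripts partition $\X\times\Y$ into at most $2^t$ rectangles, and the output is constant on each.

\begin{definition}[Cost]
A \emph{finder} is a deterministic protocol that, on every pair, outputs either a constraint violated by that pair or the symbol $\bot$. For $S\subseteq\X\times\Y$, let $\cc(S)$ be the least worst-case number of bits used by a finder that never outputs $\bot$ on $S$.
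\end{definition}

The function $\cc$ is monotone under inclusion, and $\cc(R_{j,a})\le2$. Running two finders in turn gives $\cc(S\cup S')\le\cc(S)+\cc(S')$.

\begin{definition}[Rich sets]
Let $I\subsetneq[n]$, and let $U_i$, for $i\notin I$, be independent uniformly random subsets of $\F_q$. A set $X\subseteq\F_q^n$ is \emph{$I$-rich} if, with probability at least $3/4$, some $x\in X$ has $x_i\in U_i$ for all $i\notin I$. Otherwise $X$ is \emph{$I$-poor}.
\end{definition}

\begin{definition}[Closed pairs]
For $I\subsetneq[n]$ and $D\subseteq[M]$, the pair $(I,D)$ is \emph{closed} if $|\partial J\setminus I|\ge|J|$ for every $J\subseteq[M]\setminus D$ with $|J|\le W$.
\end{definition}

The last notion is a version of the expander closure of Alekhnovich and Razborov~\cite{AR}.

\subsection{Rich rectangles have high cost}\label{sec:rank}

We use Razborov's rank method~\cite{Raz90}. As in the work of Pitassi and Robere~\cite{PR}, the matrix comes from a witness to high Nullstellensatz degree. Its submatrices are bounded by the argument of Croot, Lev and Pach~\cite{CLP,EG}. Playing a random set against its complement is an idea from the sunflower literature~\cite{ALWZ}.

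\begin{lemma}[Rank lemma]\label{lem:rank}
Let $(I,D)$ be closed, and let $X$ and $Y$ be $I$-rich. If no pair in $X\times Y$ violates a constraint in $D$, then $\cc(X\times Y)\ge\Delta$.
\end{lemma}

\begin{proof}
Let $F=[n]\setminus I$ and $\nu=|F|$. All matrices in this proof are over $\F_q$.

\medskip\noindent\emph{Step 1: an invertible matrix.}
Define $\lambda:\F_q\to\F_q$ by $\lambda(0)=2$ and $\lambda(t)=1$ for $t\ne0$. This function has no zeros, and $\sum_t\lambda(t)=1$. For $c\in\F_q$, define $\psi_c(c)=1-\lambda(c)^{-1}$ and $\psi_c(t)=1$ for $t\ne c$. Then $\sum_t\lambda(t)\psi_c(t)=0$. For $a\in\F_q^F$ put
\[
\Psi_j(a)=\prod_{i\in e_j\cap F}\psi_{c^j_i}(a_i),\qquad
h_J(a)=\prod_{i\in F}\lambda(a_i)\prod_{j\in J}\Psi_j(a),\qquad
h=\sum_{\substack{J\subseteq[M]\setminus D\\|J|\le W}}(-1)^{|J|}h_J.
\]

Each $h_J$ in this sum is a product of univariate functions, one for each coordinate in $F$. For $i\in\partial J\setminus I$ the factor has the form $\lambda\psi_c$, so its values sum to zero. Since $(I,D)$ is closed, there are at least $|J|$ such coordinates. A function $\F_q\to\F_q$ is a polynomial of degree at most $q-1$, and its coefficient of $t^{q-1}$ is minus the sum of its values. Therefore
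\begin{equation}\label{eq:degree}
\deg h_J\le(q-1)\nu-|J|,
\end{equation}
and $\sum_ah_J(a)=0$ when $J\neq\emptyset$. It follows that $\sum_ah(a)=\sum_ah_\emptyset(a)=1$.

Let $H$ be the $q^\nu\times q^\nu$ matrix with entries $H(u,v)=h(u-v)$. Then $H=\sum_ah(a)\Pi_a$, where $\Pi_a$ is the permutation matrix of translation by $a$. These matrices commute and satisfy $\Pi_a^q=\mathrm{Id}$. In characteristic $q$ we get $H^q=\sum_ah(a)^q\,\mathrm{Id}=\mathrm{Id}$. So $H$ is invertible.

\medskip\noindent\emph{Step 2: submatrices of low rank.}
Fix $j\notin D$. Say that $a\in\F_q^F$ \emph{misses} $j$ if $a_i\ne c^j_i$ for all $i\in e_j\cap F$. In that case $\Psi_j(a)=1$, so the terms of $h(a)$ indexed by $J\not\ni j$ and by $J\cup\{j\}$ cancel whenever $|J|<W$. Thus, at all points that miss $j$, the function $h$ agrees with
\[
h^{(j)}=(-1)^W\sum_{\substack{J\subseteq[M]\setminus(D\cup\{j\})\\|J|=W}}h_J .
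\]

Expand $h^{(j)}(u-v)$ into monomials, each with individual degrees at most $q-1$. By~\eqref{eq:degree}, every monomial has degree at most $((q-1)\nu-W)/2$ in $u$ or in $v$. Group the monomials according to this factor of low degree. Each group is a matrix of rank at most one. So the matrix $\big(h^{(j)}(u-v)\big)_{u,v}$ has rank at most
\begin{equation}\label{eq:lowrank}
2\,\Big|\Big\{\alpha\in\{0,\dots,q-1\}^F:\sum_i\alpha_i\le\frac{(q-1)\nu-W}{2}\Big\}\Big|
\le2q^\nu\exp\Big(-\frac{W^2}{2nq^2}\Big),
\end{equation}
where we applied Hoeffding's inequality to a uniformly random $\alpha$.

\medskip\noindent\emph{Step 3: mapping most of $H$ into $X\times Y$.}
Let $U_i\subseteq\F_q$, for $i\in F$, be independent uniformly random subsets, and define
\begin{align*}
A&=\{u\in\F_q^F:\text{some }x\in X\text{ has }x_i-u_i\in U_i\text{ for all }i\in F\},\\
B&=\{v\in\F_q^F:\text{some }y\in Y\text{ has }y_i-v_i\notin U_i\text{ for all }i\in F\}.
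\end{align*}
Translates and complements of uniformly random subsets are uniformly random. By richness, each $u$ lies in $A$ with probability at least $3/4$, and likewise for $B$. So we can fix the sets $U_i$ with $|A|+|B|\ge\frac32q^\nu$. Deleting a row or a column lowers the rank by at most one, so the submatrix of $H$ on $A\times B$ has rank at least $q^\nu/2$.

Choose witnesses $x(u)\in X$ for $u\in A$ and $y(v)\in Y$ for $v\in B$. For $i\in F$ we have $x(u)_i-u_i\in U_i$ and $y(v)_i-v_i\notin U_i$. Hence
\begin{equation}\label{eq:differ}
u_i-v_i\ne x(u)_i-y(v)_i\qquad\text{for all }u\in A,\ v\in B,\ i\in F.
\end{equation}

Run an optimal finder for $X\times Y$ on the inputs $(x(u),y(v))$. This partitions $A\times B$ into at most $2^{\cc(X\times Y)}$ rectangles. On each of them, all pairs $(x(u),y(v))$ violate one fixed constraint $j$, and $j\notin D$ by assumption. By~\eqref{eq:differ}, $u-v$ misses $j$ throughout the rectangle. So the corresponding submatrix of $H$ has rank at most~\eqref{eq:lowrank}. Subadditivity of rank gives
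\[
\frac{q^\nu}{2}\le2^{\cc(X\times Y)}\cdot2q^\nu\exp\Big(-\frac{W^2}{2nq^2}\Big),
\]
which implies the lemma.
\end{proof}

\subsection{Shortening a protocol}\label{sec:compress}

We need the theorem of Park and Pham, formerly the Kahn--Kalai conjecture.

\begin{fact}[{\cite[Theorem 1.1]{PP}}]\label{fact:PP}
There is an absolute constant $K\ge1$ with the following property. Let $\mathcal H$ be a family of subsets of a finite set $\Omega$, each of size at most $\ell$, where $\ell\ge2$. Form a random subset of $\Omega$ by including each element independently with probability $\tau$. Suppose it contains a member of $\mathcal H$ with probability less than $1/2$. Then there is a family $\cG$ of subsets of $\Omega$ such that each member of $\mathcal H$ contains a member of $\cG$, and $\sum_{S\in\cG}\big(\tau/(K\log\ell)\big)^{|S|}\le1/2$.
\end{fact}

Set $p=1/(4K\log n)$. For a partial assignment $\alpha$ of values in $\F_q$ to coordinates, let $|\alpha|$ be the size of its domain.

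\begin{cor}\label{cor:cover}
If $X$ is $I$-poor, there is a family $\cG$ of non-empty partial assignments, with domains in $[n]\setminus I$, such that every $x\in X$ extends a member of $\cG$ and $\sum_{\alpha\in\cG}p^{|\alpha|}\le1/2$.
\end{cor}

\begin{proof}
Take $\Omega=([n]\setminus I)\times\F_q$, and let $\mathcal H$ consist of the sets $\{(i,x_i):i\notin I\}$ for $x\in X$. The hypothesis of Fact~\ref{fact:PP} holds with $\tau=1/4$ and $\ell=n$. Indeed, otherwise the union of two independent samples, which has density $7/16<1/2$, would contain a member of $\mathcal H$ with probability at least $3/4$, and $X$ would be $I$-rich. From the resulting family, discard the sets that are not partial assignments. The bound on the sum excludes the empty set.
\end{proof}

\begin{lemma}[Compression lemma]\label{lem:compress}
Let $T$ be a triangle, and let $X,Y\subseteq\F_q^n$ satisfy $\cc(T\cap(X\times Y))<\Delta$. Then there are $X'\subseteq X$ and $Y'\subseteq Y$ with
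\[
\mu(X\setminus X')+\mu(Y\setminus Y')\le2^{-w}
\qquad\text{and}\qquad
\cc(T\cap(X'\times Y'))\le\Delta/3.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: a tree of states.}
A \emph{state} $\sigma$ consists of sets $X_\sigma\subseteq X$ and $Y_\sigma\subseteq Y$, a set of coordinates $I_\sigma$ partitioned into $I^1_\sigma$ and $I^2_\sigma$, and a set of constraints $D_\sigma$, such that:
\begin{enumerate}
\item[(a)] all points of $X_\sigma$ agree on $I^1_\sigma$, and all points of $Y_\sigma$ agree on $I^2_\sigma$;
\item[(b)] no pair in $X_\sigma\times Y_\sigma$ violates a constraint in $D_\sigma$;
\item[(c)] $|\partial D_\sigma\setminus I_\sigma|\le|D_\sigma|\le|I_\sigma|/5$.
\end{enumerate}
The root has $X_\sigma=X$, $Y_\sigma=Y$ and $I_\sigma=D_\sigma=\emptyset$. A state with $|I_\sigma|\ge w$ is \emph{deep} and has no children. The children of any other state are defined as follows; data that we do not mention are inherited.

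\smallskip
\emph{Case 1: $(I_\sigma,D_\sigma)$ is not closed.} Fix $J\subseteq[M]\setminus D_\sigma$ with $|J|\le W$ and $|\partial J\setminus I_\sigma|<|J|$. There is one child for each of the $(16q)^{|J|}$ ways to choose $i_j\in e_j$ and $t_j\in\F_q$ for all $j\in J$. This child has constraint set $D'=D_\sigma\cup J$ and point sets
\[
\{x\in X_\sigma:x_{i_j}=t_j\ \ \forall j\in J\},\qquad
\{y\in Y_\sigma:y_{i_j}\ne t_j-c^j_{i_j}\ \ \forall j\in J\}.
\]
Properties (a) and (b) are immediate. Since $\partial D'\subseteq\partial D_\sigma\cup\partial J$, we have $|\partial D'\setminus I_\sigma|\le|D'|$. Also $|D'|\le w/5+W\le2W$, so Lemma~\ref{lem:instance}(ii) gives $6|D'|\le|\partial D'|\le|I_\sigma|+|D'|$. This proves (c). Note that every pair in $X_\sigma\times Y_\sigma$ that violates no constraint in $J$ lies in the rectangle of some child.

\smallskip
\emph{Case 2: $(I_\sigma,D_\sigma)$ is closed.} Here rich and poor refer to $I_\sigma$. By Lemma~\ref{lem:rank}, property (b) and the hypothesis on $T$, the set $T\cap(X_\sigma\times Y_\sigma)$ contains no rectangle with two rich sides. We claim that there are poor sets $X^\circ\subseteq X_\sigma$ and $Y^\circ\subseteq Y_\sigma$ such that
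\begin{equation}\label{eq:poor}
(x,y)\in T\cap(X_\sigma\times Y_\sigma)\quad\Longrightarrow\quad x\in X^\circ\ \text{ or }\ y\in Y^\circ.
\end{equation}
If $X_\sigma$ is poor, take $X^\circ=X_\sigma$ and $Y^\circ=\emptyset$. Otherwise write $T=\{(x,y):f(x)>g(y)\}$, and let $\theta$ be the largest value of $f$ on $X_\sigma$ for which $X^\theta=\{x\in X_\sigma:f(x)\ge\theta\}$ is rich. Put
\[
X^\circ=\{x\in X_\sigma:f(x)>\theta\},\qquad Y^\circ=\{y\in Y_\sigma:g(y)<\theta\}.
\]
The first set is poor by the choice of $\theta$, and the second is poor because $X^\theta\times Y^\circ\subseteq T$. A pair in $T$ with $f(x)\le\theta$ has $g(y)<\theta$, so~\eqref{eq:poor} holds.

Let $\cG_1$ and $\cG_2$ be the families given by Corollary~\ref{cor:cover} for $X^\circ$ and $Y^\circ$. For each $\alpha\in\cG_1$, create a child by restricting $X_\sigma$ to the extensions of $\alpha$ and adding the domain of $\alpha$ to $I^1_\sigma$. For each member of $\cG_2$, do the same with $Y_\sigma$ and $I^2_\sigma$. Properties (a)--(c) are preserved.

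\smallskip
In both cases $|I_\sigma|+|D_\sigma|$ strictly increases, so the tree is finite.

\medskip\noindent\emph{Step 2: deleting the deep states.}
Give a state the weight $\omega(\sigma)=p^{|I_\sigma|}(16q)^{-|D_\sigma|}$. In both cases the weights of the children sum to at most the weight of the parent. So the deep states have total weight at most 1.

For a deep state $\sigma$, property (a) shows that one of $X_\sigma$ and $Y_\sigma$ has measure at most $q^{-|I_\sigma|/2}$. Delete this set from $X$ or from $Y$, respectively. Let $X'$ and $Y'$ be what remains after doing so for all deep states. By (c),
\[
q^{-|I_\sigma|/2}\le\omega(\sigma)\Big(p^{-1}(16q)^{1/5}q^{-1/2}\Big)^{|I_\sigma|}\le\omega(\sigma)\,2^{-w},
\]
because $p^{-1}q^{-3/10}=O(\log^{-1/5}n)$ tends to zero. So the total deleted measure is at most $2^{-w}$. No pair of $X'\times Y'$ lies in the rectangle of a deep state.

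\medskip\noindent\emph{Step 3: the protocol.}
The players first check that $(x,y)\in X\times Y$, and output $\bot$ if not. They then walk down the tree, keeping $(x,y)\in X_\sigma\times Y_\sigma$.

In Case 1 they exchange $x|_{e_j}$ and $y|_{e_j}$ for all $j\in J$. If one of these constraints is violated, they output it. Otherwise they move to the first child whose rectangle contains $(x,y)$, which both can identify.

In Case 2 they announce whether $x\in X^\circ$ and whether $y\in Y^\circ$, and output $\bot$ if neither holds. If $x\in X^\circ$, Alice selects a member of $\cG_1$ that $x$ extends. Otherwise Bob selects a member of $\cG_2$ that $y$ extends. The selecting player uses one bit to say whether the corresponding child is deep. If it is, the output is $\bot$. If not, the player sends the partial assignment, and they move to that child.

This protocol is a finder. By~\eqref{eq:poor} and Step 2, it never outputs $\bot$ on $T\cap(X'\times Y')$. The partial assignments sent are non-empty and have total size less than $w$, so all rounds of Case 2 together use $O(w\log n)$ bits. By (c), at most $w/5$ constraints are inspected in Case 1, at $O(\log q)$ bits each. The total is $O(w\log n)=o(n/q^{12})$, which is at most $\Delta/3$.
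\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:triangles}]
Suppose that $T_1,\dots,T_\ell$ is a refutation with $\ell\le2^{w-3}$. Starting from $X=Y=\F_q^n$, we treat the triangles in order. We maintain that $\cc(S\cap(X\times Y))\le\Delta/3$ whenever $S$ is an axiom or a triangle already treated. Axioms have cost at most $2\le\Delta/3$, and shrinking $X$ and $Y$ does not increase any cost. The next triangle $T_i$ lies in the union of two such sets, so $\cc(T_i\cap(X\times Y))\le2\Delta/3$. We replace $X,Y$ by the sets $X',Y'$ of Lemma~\ref{lem:compress}, which restores the invariant.

At the end, $\cc(X\times Y)\le\Delta/3$ and $\mu(X),\mu(Y)\ge7/8$. We check that both sets are $\emptyset$-rich. With probability at least $1-n2^{-q}$, all the random sets $U_i$ are non-empty. Conditioned on this event, a uniform point of $\prod_iU_i$ is uniform in $\F_q^n$, by symmetry. So $\prod_iU_i$ meets $X$ with probability at least $\frac78(1-n2^{-q})\ge\frac34$, and likewise for $Y$.

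The pair $(\emptyset,\emptyset)$ is closed by Lemma~\ref{lem:instance}(ii). Lemma~\ref{lem:rank} now gives $\cc(X\times Y)\ge\Delta$, a contradiction.
\end{proof}

\subsection{Packing polytopes}

Our graph consists of two copies of a consistency graph in the style of Feige et al.~\cite{FGLSS}, joined by a perfect matching.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The vertices of $G$ are the triples $(k,j,a)$ with $k\in\{1,2\}$, $j\in[M]$ and $a\in\F_q^{e_j}$. There are two kinds of edges:
\begin{itemize}
\item $(k,j,a)$ is joined to $(k,j',a')$ if $a$ and $a'$ differ on a coordinate of $e_j\cap e_{j'}$ (we allow $j=j'$);
\item $(1,j,a)$ is joined to $(2,j,a-c^j)$.
\end{itemize}
Thus $N=2nq^{33}$. By Lemma~\ref{lem:instance}(iii), all degrees are at most $16q^{34}+1=O(\log^{136}N)$.

A stable set has at most one vertex for each pair $(k,j)$. If it had $2M$ vertices, there would be $x,y\in\F_q^n$ such that it consists of the vertices $(1,j,x|_{e_j})$ and $(2,j,y|_{e_j})$. But $(x,y)$ violates some constraint, so two of these vertices are adjacent. Hence the integer optimum is at most $2M-1$.

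Consider a BB tree with $s$ leaves that solves the problem. The LP value of each non-empty leaf atom is at most $2M-1$. So the same tree proves the integer-infeasibility of
\[
Q_G=P_G\cap\{z:\ip{\ones}{z}\ge2M\}.
\]
Identify $x\in\X$ with the incidence vector of $\{(1,j,x|_{e_j}):j\in[M]\}$, and $y\in\Y$ with that of $\{(2,j,y|_{e_j}):j\in[M]\}$. These identifications are injective by Lemma~\ref{lem:instance}(iii). The inequality of the edge from $(1,j,a)$ to $(2,j,a-c^j)$ is violated exactly on $R_{j,a}$. Every other inequality of $Q_G$ holds on all of $\X\times\Y$.

Apply Propositions~\ref{prop:sim} and~\ref{prop:triangles} with $b=\lceil n\log q\rceil+1$. Since $\binom{b+r}{r}\le(b+1)^r$, we obtain
\[
(N+1)\,s^{1+\log(b+1)}>2^{w-3}.
\]
Therefore $\log s=\Omega(w/\log n)=\Omega\big(N/(q^{46}\log n)\big)=\Omega(N/\log^{185}N)$.
\end{proof}

The proof is unchanged if we add to $P_G$ any inequalities that are valid for the stable sets of $G$ and involve only one of the two copies. A clique with three or more vertices lies in one copy, so the theorem also holds for the formulation with all clique inequalities.

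\subsection{Set-cover, cutting planes and monotone circuits}

\begin{cor}
For the graphs of Theorem~\ref{thm:main}, every BB tree that solves the set-cover problem
\[
\min\{\ip{\ones}{z}:z\in\{0,1\}^N,\ z_u+z_v\ge1\text{ for every edge }uv\}
\]
has size $2^{\Omega(N/\log^{185}N)}$. The same bound holds for the number of cuts in a CG proof of the integer-infeasibility of $Q_G$.
\end{cor}

\begin{proof}
As in~\cite{DDM}, we use the map $z\mapsto\ones-z$. It exchanges the covering and packing problems, and takes BB trees to BB trees of the same size. For the second statement, a CG cut is one side of a disjunction whose other side has an empty atom. So a CG proof with $\ell$ cuts gives a BB tree with $\ell+1$ leaves.
\end{proof}

In a \emph{monotone real circuit}, each gate computes a non-decreasing function of two real arguments. Monotone Boolean circuits are a special case.

\begin{cor}\label{cor:circuits}
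There is a family of monotone Boolean functions in NP that, for infinitely many input lengths $m$, requires monotone real circuits of size $2^{m/\log^{O(1)}m}$.
\end{cor}

\begin{proof}
For a 0/1 vector $\xi$ indexed by the pairs $(j,a)$, let $\Phi(\xi)=1$ if and only if some $x\in\F_q^n$ has $\xi_{j,x|_{e_j}}=1$ for all $j$. Let $\xi^x$ have ones exactly at the positions $(j,x|_{e_j})$, and let $\zeta^y$ have zeros exactly at the positions $(j,y|_{e_j}+c^j)$. Then $\Phi(\xi^x)=1$, and $\Phi(\zeta^y)=0$ by Lemma~\ref{lem:instance}(i).

Given a circuit for $\Phi$, associate with each gate $\gamma$ the triangle $\{(x,y):\gamma(\xi^x)>\gamma(\zeta^y)\}$, as in~\cite{HPnote}. The input $(j,a)$ gives $R_{j,a}$, and the output gives $\X\times\Y$. By monotonicity, the triangle of a gate lies in the union of the triangles of its two arguments. So Proposition~\ref{prop:triangles} shows that there are more than $2^{w-3}$ gates.

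It remains to remove the dependence on the choice made in Lemma~\ref{lem:instance}. Index $\xi$ by $[M]\times\F_q^{16}$. Encode lists of $M$ scopes by bit strings $\beta$ of a fixed length $O(M\log n)$. Let $\Phi^*(\xi,\eta)=1$ if and only if there is a list whose encoding satisfies $(\beta,\ones-\beta)\le\eta$ and whose function $\Phi$ accepts $\xi$. Then $\Phi^*$ is monotone, lies in NP, and has $n\log^{O(1)}n$ inputs. Fixing $\eta$ to $(\beta,\ones-\beta)$ for our list recovers the hard function $\Phi$.
\end{proof}

\section{BB hardness for perturbed compact polytopes}\label{sec:noise}

We now allow polynomially many constraints, and remove the polylogarithmic loss in terms of the dimension. The variables are $z=(x,y)\in[0,1]^n\times[0,1]^n$. Let
\[
k=\lceil400\ln n\rceil,\qquad m=2n\cdot4^k=n^{O(1)}.
\]
Independently for each $j\in[m]$, choose $k$ distinct variables of $x$ and $k$ distinct variables of $y$ uniformly at random. For each chosen variable $z_i$, take the literal $z_i$ or $1-z_i$ according to a fair coin. Let $L^1_j(x)$ and $L^2_j(y)$ be the sums of the chosen literals in $x$ and in $y$, and let $L_j=L_j^1+L_j^2$. Let $\gamma_j\in\R^{2n}$ have independent Gaussian entries of mean 0 and variance $1/20^2$ on the $2k$ chosen variables, and zeros elsewhere. Define
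\[
Q=\Big\{z\in[0,1]^{2n}:L_j(z)+\ip{\gamma_j}{z}\ge\frac k5\quad\forall j\in[m]\Big\}.
\]

\begin{thm}\label{thm:noise}
With probability $1-o(1)$, the polytope $Q$ contains no integer point, and a BB tree needs $2^{\Omega(n)}$ nodes to prove this. The same holds for the polytope $\{z\in[0,1]^{2n}:L_j(z)\ge1\ \forall j\}$ of the underlying CNF formula.
\end{thm}

Let $\X=\Y=\{0,1\}^n$, $\delta=2^{-51}$ and $t=\lfloor\delta n/k\rfloor$. The axioms in this section are the rectangles $A_j\times B_j$, where
\[
A_j=\{x\in\X:L^1_j(x)<2k/5\},\qquad B_j=\{y\in\Y:L_j^2(y)<2k/5\}.
\]
Hoeffding's inequality gives $\mu(A_j),\mu(B_j)\le e^{-k/50}\le n^{-8}$.

\begin{lemma}\label{lem:random}
With probability $1-o(1)$, the following hold:
\begin{enumerate}
\item[(i)] every $z\in\{0,1\}^{2n}$ has $L_j(z)=0$ for some $j$;
\item[(ii)] $|\ip{\gamma_j}{z}|<k/5$ for all $j$ and all $z\in\{0,1\}^{2n}$;
\item[(iii)] for every $J\subseteq[m]$ of size $t$, both $\bigcap_{j\in J}A_j$ and $\bigcap_{j\in J}B_j$ have measure at most $n^{-2t}$.
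\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) fails with probability at most $4^n(1-4^{-k})^m\le(4/e^2)^n$.

For (ii), condition on the chosen variables. Each $\ip{\gamma_j}{z}$ is a centered Gaussian of variance at most $k/200$. So its absolute value reaches $k/5$ with probability at most $2e^{-4k}$. For each $j$ only $4^k$ restrictions of $z$ matter, and the failure probability is at most $2m4^ke^{-4k}=4n(16/e^4)^k=o(1)$.

For (iii), fix $J$ and reveal its $kt$ variables of $x$ one at a time. Each repeats an earlier one with conditional probability at most $kt/(n-k)\le2\delta$. So more than $kt/10$ repetitions occur with probability at most $2^{kt}(2\delta)^{kt/10}=16^{-kt}$. There are at most $m^t\le8^{kt}$ sets $J$. Hence, with probability $1-o(1)$, every $J$ involves at least $0.9kt$ distinct variables of $x$, and likewise of $y$.

Assume this holds. Given $J$, select one occurrence of each distinct variable of $x$. For uniform $x$, the selected literals are at most $kt$ independent fair bits, and their sum has mean at least $0.45kt$. On $\bigcap_{j\in J}A_j$ this sum is below $0.4kt$. By Hoeffding's inequality, the intersection has measure at most $e^{-kt/200}\le n^{-2t}$. The argument for the sets $B_j$ is the same.
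\end{proof}

The next lemma uses the bottleneck counting of Haken and Cook~\cite{HC}, in the form developed for triangles by Sokolov~\cite{Sok24} and by Beame and Whitmeyer~\cite{BW}. Bounds of this kind are known for cutting-plane proofs of random formulas of logarithmic width~\cite{FPPR,HPrandom,Sok24,Fang}. We include a proof because our axioms are larger than those given by clauses.

\begin{lemma}\label{lem:bottleneck}
If item (iii) of Lemma~\ref{lem:random} holds, then every triangle refutation from the axioms $A_j\times B_j$ has length greater than $n^t/2$.
\end{lemma}

\begin{proof}
Call $S\subseteq\X\times\Y$ \emph{$u$-narrow} if each row $S\cap(\{x\}\times\Y)$ and each column $S\cap(\X\times\{y\})$ lies in a union of at most $u$ axioms. Let $T=\{(x,y):f(x)>g(y)\}$, and suppose that $S=T\cap(X\times Y)$ is $2t$-narrow. We show that $S$ becomes $t$-narrow after deleting measure at most $n^{-t}$ from each of $X$ and $Y$.

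Build a tree whose nodes are labeled by sets $J\subseteq[m]$, with root $\emptyset$. Put $Y_J=Y\setminus\bigcup_{j\in J}B_j$. A node is a leaf if $|J|=t$ or $Y_J=\emptyset$. Otherwise let $y_J$ minimize $g$ over $Y_J$. Cover the column of $S$ at $y_J$ by at most $2t$ axioms, each of which meets that column. For each of their indices $j$, create the child $J\cup\{j\}$. Here $j\notin J$, because $y_J\in B_j$.

Delete from $X$ the set $\bigcap_{j\in J}A_j$ for every node with $|J|=t$. This removes measure at most $(2t)^tn^{-2t}\le n^{-t}$. For a surviving $x$, take a deepest node $J$ such that $x\in A_j$ for all $j\in J$. Then $|J|<t$. If $(x,y)\in S$ for some $y\in Y_J$, then $(x,y_J)\in S$ by the choice of $y_J$. This gives a child $J\cup\{j\}$ with $x\in A_j$, contrary to the choice of $J$. So the axioms indexed by $J$ cover the row of $S$ at $x$. Columns are treated symmetrically, maximizing $f$ in place of minimizing $g$.

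Now suppose there is a refutation of length at most $n^t/2$. Axioms are $t$-narrow, and the union of two $t$-narrow sets is $2t$-narrow. Treating the triangles in order, we arrive at a $t$-narrow rectangle $X\times Y$ with $\mu(X),\mu(Y)\ge1/2$. Any one of its rows shows that $Y$ is covered by $t$ of the sets $B_j$. Then $\mu(Y)\le tn^{-8}<1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
Assume the conclusions of Lemma~\ref{lem:random}. By (i) and (ii), neither polytope contains an integer point. By (ii), a 0/1 point that violates the $j$-th inequality of either polytope has $L_j<2k/5$, and so lies in $A_j\times B_j$. No 0/1 point violates the bounds $0\le z\le\ones$.

Suppose a BB tree with $s$ leaves proves the integer-infeasibility of either polytope, and let $r=\lfloor\log s\rfloor$. Proposition~\ref{prop:sim}, with $b=n+1$, and Lemma~\ref{lem:bottleneck} give
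\[
(2n+1)\,2^{r+1}\binom{n+1+r}{r}>\frac{n^t}{2}\ge2^{cn}
\]
for an absolute constant $c>0$, since $t=\Theta(n/\log n)$. If $r\le\e n$ for a constant $\e<1/2$, the left-hand side is at most $2^{O(\e\log(1/\e))n}$. This is impossible when $\e$ is small enough. Hence $s\ge2^r=2^{\Omega(n)}$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AR} M.~Alekhnovich and A.~Razborov. Lower bounds for polynomial calculus: non-binomial case. In \emph{FOCS}, 2001.

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.}, 194, 2021.

\bibitem{SP} P.~Beame, N.~Fleming, R.~Impagliazzo, A.~Kolokolova, D.~Pankratov, T.~Pitassi, and R.~Robere. Stabbing planes. In \emph{ITCS}, 2018.

\bibitem{BW} P.~Beame and M.~Whitmeyer. Multiparty communication complexity of collision-finding and cutting planes proofs of concise pigeonhole principles. In \emph{ICALP}, 2025.

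\bibitem{CFMSY} B.~Cavalar, T.~Bor\'em Fabris, P.~Mukhopadhyay, S.~Srinivasan, and A.~Yehudayoff. Derandomized sunflowers and radical lower bounds. arXiv:2611.23109, 2026.

\bibitem{CKR} B.~Cavalar, M.~Kumar, and B.~Rossman. Monotone circuit lower bounds from robust sunflowers. \emph{Algorithmica}, 84, 2022.

\bibitem{Chvatal} V.~Chv\'atal. Hard knapsack problems. \emph{Oper. Res.}, 28, 1980.

\bibitem{CLP} E.~Croot, V.~Lev, and P.~Pach. Progression-free sets in $\Z_4^n$ are exponentially small. \emph{Ann. of Math.}, 185, 2017.

\bibitem{DT} D.~Dadush and S.~Tiwari. On the complexity of branching proofs. In \emph{CCC}, 2020.

\bibitem{DDMrandom} S.~Dey, Y.~Dubey, and M.~Molinaro. Branch-and-bound solves random binary IPs in polytime. In \emph{SODA}, 2021.

\bibitem{DDM} S.~Dey, Y.~Dubey, and M.~Molinaro. Lower bounds on the size of general branch-and-bound trees. arXiv:2103.09807, 2021.

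\bibitem{EG} J.~Ellenberg and D.~Gijswijt. On large subsets of $\F_q^n$ with no three-term arithmetic progression. \emph{Ann. of Math.}, 185, 2017.

\bibitem{Fang} W.~Fang, X.~Li, J.~Liu, J.~Luo, Y.~Tong, and K.~Xu. Self-referential $K$-SAT and the finite analogue of G\"odel's incompleteness theorem. arXiv:2607.01671, 2026.

\bibitem{FGLSS} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 43, 1996.

\bibitem{FGI} N.~Fleming, M.~G\"o\"os, R.~Impagliazzo, T.~Pitassi, R.~Robere, L.-Y. Tan, and A.~Wigderson. On the power and limitations of branch and cut. In \emph{CCC}, 2021.

\bibitem{FPPR} N.~Fleming, D.~Pankratov, T.~Pitassi, and R.~Robere. Random $\Theta(\log n)$-CNFs are hard for cutting planes. In \emph{FOCS}, 2017.

\bibitem{GGKS} A.~Garg, M.~G\"o\"os, P.~Kamath, and D.~Sokolov. Monotone circuit lower bounds from resolution. In \emph{STOC}, 2018.

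\bibitem{GP} M.~Gl\"aser and M.~Pfetsch. Sub-exponential lower bounds for branch-and-bound with general disjunctions via interpolation. In \emph{SODA}, 2024. arXiv:2308.04320.

\bibitem{HC} A.~Haken and S.~Cook. An exponential lower bound for the size of monotone real circuits. \emph{J. Comput. System Sci.}, 58, 1999.

\bibitem{HPrandom} P.~Hrube\v{s} and P.~Pudl\'ak. Random formulas, monotone circuits, and interpolation. In \emph{FOCS}, 2017.

\bibitem{HPnote} P.~Hrube\v{s} and P.~Pudl\'ak. A note on monotone real circuits. \emph{Inform. Process. Lett.}, 131, 2018.

\bibitem{Jeroslow} R.~Jeroslow. Trivial integer programs unsolvable by branch-and-bound. \emph{Math. Program.}, 6, 1974.

\bibitem{LD} A.~Land and A.~Doig. An automatic method of solving discrete programming problems. \emph{Econometrica}, 28, 1960.

\bibitem{Lenstra} H.~W. Lenstra, Jr. Integer programming with a fixed number of variables. \emph{Math. Oper. Res.}, 8, 1983.

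\bibitem{LMMPZ} S.~Lovett, R.~Meka, I.~Mertz, T.~Pitassi, and J.~Zhang. Lifting with sunflowers. In \emph{ITCS}, 2022.

\bibitem{PP} J.~Park and H.~T. Pham. A proof of the Kahn--Kalai conjecture. \emph{J. Amer. Math. Soc.}, 37, 2024.

\bibitem{PR} T.~Pitassi and R.~Robere. Lifting Nullstellensatz to monotone span programs over any field. In \emph{STOC}, 2018.

\bibitem{Raz85} A.~Razborov. Lower bounds on the monotone complexity of some Boolean functions. \emph{Dokl. Akad. Nauk SSSR}, 281, 1985.

\bibitem{Raz90} A.~Razborov. Applications of matrix methods to the theory of lower bounds in computational complexity. \emph{Combinatorica}, 10, 1990.

\bibitem{Sok17} D.~Sokolov. Dag-like communication and its applications. In \emph{CSR}, 2017.

\bibitem{Sok24} D.~Sokolov. Random $(\log n)$-CNF are hard for cutting planes (again). In \emph{STOC}, 2024.

\end{thebibliography}
\end{document}
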